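\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Scattering outside trapping obstacles]{Scattering for the defocusing
Schr\"odinger equation outside trapping obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all finite energy solutions of the defocusing nonlinear
Schr\"odinger equation with exponent $7/3<p<5$ scatter outside a class of
trapping obstacles of $\R^3$. The class contains any two or three disjoint
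balls, any finite family of disjoint strictly convex bodies with a common
plane of symmetry, and the solid torus. No pressure or no-eclipse condition is
needed. The proof combines a scale invariant Strichartz estimate, which
survives the loss in the smoothing effect, with an interaction Morawetz
estimate obtained by reflection.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Theta\subset\R^3$ be the closure of a smooth bounded open set, and
$\Omega=\R^3\setminus\Theta$. The \emph{defocusing nonlinear Schr\"odinger
equation} outside the obstacle $\Theta$ reads
\begin{equation}\label{eq:nls}
i\partial_tu+\Delta_Du=|u|^{p-1}u,\qquad u(0)=u_0\in H^1_0(\Omega),
\end{equation}
where $\Delta_D$ is the Dirichlet Laplacian. We consider the exponents between
the mass-critical and the energy-critical ones, $7/3<p<5$.

A global solution, extended by zero inside the obstacle, is said to
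\emph{scatter} if there are $u_\pm\in H^1(\R^3)$ with
\[
\|u(t)-e^{it\Delta}u_\pm\|_{H^1(\R^3)}\longrightarrow0
\quad\text{as }t\to\pm\infty .
\]
For small data, this is a matter of global Strichartz estimates. For large
data, one also needs a Morawetz estimate, to show that the nonlinear solution
decays at all.

Without obstacle, scattering for all data is due to \cite{GV85}; a simpler
proof follows from the interaction Morawetz estimate of \cite{CKSTT}. Outside
a non-trapping obstacle, the Cauchy problem was studied by \cite{BGTe}, and
solved for all $p<5$ by \cite{PV09}. Outside a star-shaped obstacle,
scattering was obtained by \cite{PV09} for the cubic equation and by
\cite{IP10} for the subquintic range; see also \cite{Iva10}, and \cite{KVZ16}
for the quintic equation, outside one strictly convex obstacle.

When a ray is trapped, both ingredients are in question. On the linear side,
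the local smoothing effect no longer gains half a derivative \cite{Bur04}. For
hyperbolic trapping the loss can be logarithmic, and it was discovered in
\cite{BGH10} that it need not be passed on to the Strichartz estimates.
Lafontaine \cite{Laf17} proved this outside two strictly convex obstacles, and
then \cite{Laf18} outside several, under the conditions of Ikawa
\cite{Ika88}. On surfaces of negative curvature, the pressure condition was
removed in \cite{HSTZ}.

On the nonlinear side, a Morawetz weight must degenerate along every trapped
ray. Large data scattering is known for the Schr\"odinger equation with two
repulsive potentials \cite{Laf20}, a model for two obstacles, and for variable
coefficients when a damping term acts on the trapping region \cite{LS25}. The
critical wave equation outside weakly trapping obstacles is studied in
\cite{Laf22,LL26}. For \eqref{eq:nls}, to our knowledge, large data scattering
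has remained open for every trapping obstacle, even for two balls.

We prove it for the following obstacles. Write $x=(x',x_3)$, and let $n$ be
the unit normal to $\partial\Omega$ pointing into $\Omega$. We assume that, in
suitable orthonormal coordinates,
\begin{equation}\tag{G}\label{eq:G}
n_3=\kappa\,x_3\quad\text{on }\partial\Omega,\qquad
\text{for some }\kappa\in C^\infty(\partial\Omega),\ \kappa>0 .
\end{equation}

\begin{thm}\label{thm:main}
Assume \eqref{eq:G}, and let $7/3<p<5$. For every $u_0\in H^1_0(\Omega)$, the
equation \eqref{eq:nls} has a unique solution in
$C(\R;H^1_0(\Omega))\cap L^{p-1}_{\rm loc}(\R;L^\infty(\Omega))$, and this
solution scatters.
\end{thm}

Condition \eqref{eq:G} holds for any finite union of disjoint convex bodies
with positive curvature which are symmetric with respect to $\{x_3=0\}$. In
particular it holds for any two or three disjoint balls. It also holds for the
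round solid torus, and for
\[
\Theta=\{x_3^2\le\Phi(x')\}
\]
whenever $\Phi$ is smooth, $0$ is a regular value of $\Phi$, and
$\{\Phi\ge0\}$ is compact. The billiard in the plane $\{x_3=0\}$ can therefore
be any smooth billiard. It may be closed or chaotic, and have elliptic or
gliding orbits.

The linear part of the proof shows that, in spite of this trapping, all the
non-endpoint Euclidean estimates for $H^1$ data hold, with a frequency
localization in the critical case.

\begin{thm}\label{thm:lin}
Assume \eqref{eq:G}, and let $2<a\le\infty$, $2\le b\le\infty$.
\begin{enumerate}
\item If $\frac2a+\frac3b=\frac12$ and $\psi\in C_c^\infty((0,\infty))$, then
for $0<h\le1$
\[
\|e^{it\Delta_D}\psi(-h^2\Delta_D)u_0\|_{L^a(\R;L^b(\Omega))}
\le Ch^{-1}\|u_0\|_{L^2}.
\]
\item If $\frac12<\frac2a+\frac3b\le\frac32$, then for $u_0\in H^1_0(\Omega)$
\[
\|e^{it\Delta_D}u_0\|_{L^a(\R;L^b(\Omega))}\le C\|u_0\|_{H^1}.
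\]
\end{enumerate}
\end{thm}

The power of $h$ in (1) is the one given by scaling: there is no loss.

We follow the strategy of \cite{Laf17}, which originates in \cite{BGH10}. Time
is cut into short windows. What lives away from the trapped set is summed over
the windows by a smoothing estimate without loss. For what lives near it the
smoothing estimate does lose, and the loss is recovered from the spreading of
the wave transversally to the trapped set. In \cite{Laf17} this spreading is
read on Ikawa's parametrix, which is not available for an arbitrary planar
billiard. We obtain it instead from the inequality
$\sup_{x_3}|u|^2\le\int|u||\partial_3u|\,dx_3$. Under \eqref{eq:G}, trapped
rays lie in $\{x_3=\xi_3=0\}$, so that $\partial_3u$ behaves like a
non-trapped wave. In the $L^4L^\infty$ norm, this one good factor is enough to
sum over all the windows.

The estimate on each window is the bilinear virial estimate of \cite{PV09}
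(see also \cite{CGT09}) in the horizontal variables. The nonlinear decay comes
from the same estimate in the vertical variable, applied to the solution
together with its mirror image; the reflection gives a sign to the boundary
terms. Virial estimates in a part of the variables were used for scattering on
$\R^d\times\mathbb T$ in \cite{TV16}. The multiplier $x_3\partial_3$ was used
for trapping obstacles in \cite{CSGS}, and multipliers concentrating on the
trapped set at a frequency dependent scale in \cite{BS09}.

\begin{rem}
Condition \eqref{eq:G} is a real restriction. We do not treat two strictly
convex obstacles in general position, for which we know no Morawetz estimate.
We do not treat the critical exponents $p=7/3$ and $p=5$ either.
\end{rem}

\subsection{Notations}

Throughout the paper:
\begin{itemize}
\item Functions of $H^1_0(\Omega)$ are extended by zero, and $\|\cdot\|$ is
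the norm of $L^2(\Omega)$. In $L^aL^b$ the first exponent refers to time. We
set $\|w\|_*:=\|w\|_{L^8(\R^2_{x'};L^2(\R_{x_3}))}$.
\item $R$ is a large radius, $\A:=\{R<|x|<2R\}$, and
$\zeta\in C_c^\infty(B(0,2R))$ is equal to one near $\overline{B(0,R)}$.
\item $Y$ is a smooth real vector field supported in $B(0,R)$, with
$Y=\kappa n$ on $\partial\Omega$, and
\[
T:=\partial_3-x_3Y\cdot\nabla .
\]
By \eqref{eq:G}, $T$ is tangent to $\partial\Omega$. It thus preserves the
Dirichlet condition.
\item For $0<h\le1$ and a function $w$ on $\R\times\Omega$,
\[
\N(w)^2:=h\int_\R\Big(h^{-2}\|w\|^2+\|\nabla w\|^2
+\|(i\partial_t+\Delta)w\|^2\Big)dt .
\]
\end{itemize}

Under \eqref{eq:G}, a vertical half-line which starts in $\Omega$ and moves
away from $\{x_3=0\}$ stays in $\Omega$. Hence $\Omega$ is connected. We will
use the following known facts, none of which involves \eqref{eq:G} otherwise.
\begin{itemize}
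\item[(F1)] The spectrum of $-\Delta_D$ is absolutely continuous. For
$\chi\in C_c^\infty(\R^3)$, the norm of $\chi(-\Delta_D-k^2\pm i0)^{-1}\chi$
on $L^2$ is bounded for $k$ in bounded subsets of $(0,\infty)$ \cite{Bur98}.
If $R$ is large enough and $\chi$ is supported in $\{|x|>R/2\}$, it is
$O(\langle k\rangle^{-1})$, whatever the trapping \cite{Bur02,CV02}. We fix
such an $R$, with $\Theta\subset B(0,R/2)$.
\item[(F2)] For $\psi\in C_c^\infty(\R)$, the kernel of $\psi(-h^2\Delta_D)$
is bounded by $C\phi_h(x-y)$, where $\phi_h(x):=h^{-3}\langle x/h\rangle^{-4}$.
This is a standard consequence of the Gaussian bound on the heat kernel and of
finite speed of propagation, see \cite[Chapter 7]{Ouh05}.
\item[(F3)] Let $(i\partial_t+\Delta)z=F$ in $\R\times\R^3$, with $F$
supported in $\R\times\A$. If $a>2$, $\frac2a+\frac3q=\frac32$ and
$s\in\{0,1\}$, then
\[
\|z\|_{L^aW^{s,q}}\lesssim\|z(0)\|_{H^s}+\|F\|_{L^2H^{s-1/2}},
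\]
and $e^{-it\Delta}z(t)$ converges in $H^s$ as $t\to\pm\infty$ when the
right-hand side is finite. This follows from the free Strichartz and smoothing
estimates and the Christ--Kiselev lemma \cite{CK01}; see \cite{ST02}.
\end{itemize}
The two virial identities that we need are proved in Appendix \ref{app}.

\section{A smoothing estimate without loss away from the trapping plane}

In this section we show that $u$ gains $1/8$ of a derivative near the
obstacle, while $Tu$ and $x_3u$, whose symbols vanish on the trapped set,
enjoy the non-trapping gain.

\begin{prop}\label{prop:smooth}
Let $u=e^{it\Delta_D}u_0$. For $u_0\in L^2$ if $s=0$, and $u_0\in H^1_0$ if
$s=1$,
\begin{equation}\label{eq:smooth}
\|u\|_{L^2(\R;H^{s+1/2}(\A))}+\|\zeta u\|_{L^2(\R;H^{s+1/8}(\Omega))}
\lesssim\|u_0\|_{H^s}.
\end{equation}
Assume moreover that $\|u_0\|\le1$ and that $u_0$ is in the range of
$\psi(-h^2\Delta_D)$, with $\psi\in C_c^\infty((0,\infty))$ fixed and $h$
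small. Then $w:=\zeta u$ satisfies
\begin{equation}\label{eq:N}
\N(w)\lesssim h^{-3/8},\qquad \N(Tw)+h^{-1}\N(x_3w)\lesssim h^{-1}.
\end{equation}
\end{prop}

We deduce this from an estimate for the Helmholtz equation.

\begin{lem}\label{lem:helm}
There is $k_0\ge1$ such that the following holds for $k\ge k_0$. Let $v$ be
smooth in $\overline\Omega$, with $(\Delta+k^2)v=0$ and
$v|_{\partial\Omega}=0$. Set $f:=\zeta v$ and
$N:=\sum_{j=0}^2k^{1-j}\|v\|_{H^j(\A)}$. Then
\begin{equation}\label{eq:h1}
\|f\|_{H^s}\lesssim k^{s-5/8}N\quad(0\le s\le2),\qquad
\|(\Delta+k^2)f\|\lesssim N,
\end{equation}
and, for $Q=T$ and for $Q=kx_3$,
\begin{equation}\label{eq:h2}
k\|Qf\|+\|\nabla Qf\|+\|(\Delta+k^2)Qf\|\lesssim kN .
\end{equation}
\end{lem}

\begin{proof}
The function $g:=(\Delta+k^2)f=[\Delta,\zeta]v$ is supported in $\A$, and
$\|g\|+k^{-1}\|\nabla g\|\lesssim N$. For a real vector field $X$, Lemma
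\ref{lem:virial} applied to $e^{-ik^2t}f$ gives
\begin{multline}\label{eq:rellich}
4\int\partial_jX_l\re(\partial_jf\,\partial_l\bar f)
+2\int_{\partial\Omega}X\cdot n\,|\partial_nf|^2\\
=\int(\Delta\dv X)|f|^2-\re\int\bar g\,(4X\cdot\nabla f+2f\dv X).
\end{multline}

Let $k^{-1/2}\le\epsilon\le1$, to be chosen, and
$\beta(x_3):=(x_3^2+\epsilon^2)^{-1/4}$. Uniformly in $\epsilon$,
\[
\tfrac12\beta\le(x_3\beta)'\le\beta,\quad
|(x_3\beta)'''|\lesssim\epsilon^{-2}\beta,\quad
|(x_3^2\beta)'|\le2|x_3|\beta,\quad
|(x_3^2\beta)''|\lesssim\beta .
\]
We set
\[
\mathcal M:=\int\beta|f|^2,\qquad
\mathcal E:=\int\beta\big(|\partial_3f|^2+x_3^2|\nabla f|^2
+k^2x_3^2|f|^2\big).
\]
The two fields $X$ used below satisfy $|X|\lesssim1$ and
$|\dv X|\lesssim\epsilon^{-1/2}\le k$ on the support of $f$. Since $g$ is
supported in $\A$, the last integral in \eqref{eq:rellich} is then $O(N^2)$.

\emph{The weighted estimate.} Take first $X=(0,x_3\beta)$. By \eqref{eq:G},
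$X\cdot n=\kappa\beta x_3^2$, so that
\begin{equation}\label{eq:vert}
\int\beta|\partial_3f|^2+\int_{\partial\Omega}\beta x_3^2|\partial_nf|^2
\lesssim\epsilon^{-2}\mathcal M+N^2 .
\end{equation}
Take next $X=(x_3^2\beta\,x',0)$. Then $|X\cdot n|\lesssim\beta x_3^2$,
$|\Delta\dv X|\lesssim\beta$ and, on the support of $f$,
\begin{align*}
\partial_jX_l\re(\partial_jf\,\partial_l\bar f)
&=\beta x_3^2|\nabla'f|^2
+(x_3^2\beta)'\re(\partial_3f\;x'\cdot\nabla'\bar f)\\
&\ge\tfrac12\beta x_3^2|\nabla'f|^2-C\beta|\partial_3f|^2 .
\end{align*}
With \eqref{eq:vert}, this gives
$\int\beta x_3^2|\nabla f|^2\lesssim\epsilon^{-2}\mathcal M+N^2$. Multiplying
the equation by $\beta x_3^2\bar f$, we also have
\[
k^2\int\beta x_3^2|f|^2=\int\beta x_3^2|\nabla f|^2
-\frac12\int(x_3^2\beta)''|f|^2+\re\int\beta x_3^2g\bar f .
\]
Altogether, $\mathcal E\le C_1(\epsilon^{-2}\mathcal M+N^2)$, with $C_1\ge1$
independent of $\epsilon$ and $k$. On the other hand, an integration by parts
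in $x_3$ shows that
\[
\tfrac12\mathcal M\le\int(x_3\beta)'|f|^2
\le2\int\beta|x_3||f||\partial_3f|\le k^{-1}\mathcal E .
\]
We choose $k_0=4C_1$ and $\epsilon^2=4C_1/k$, and obtain
\begin{equation}\label{eq:EM}
\mathcal E+k\mathcal M\lesssim N^2 .
\end{equation}

\emph{Proof of \eqref{eq:h1}.} Since
$1\le\epsilon^{1/2}\beta(1+x_3^2/\epsilon^2)$,
\[
\|f\|^2\le\epsilon^{1/2}\big(\mathcal M+\epsilon^{-2}k^{-2}\mathcal E\big)
\lesssim k^{-5/4}N^2 .
\]
By elliptic regularity, $\|f\|_{H^2}\lesssim k^2\|f\|+N\lesssim k^{11/8}N$. We
conclude by interpolation.

\emph{Proof of \eqref{eq:h2}.} As $\beta\gtrsim1$ on the support of $f$,
\eqref{eq:EM} gives
\begin{equation}\label{eq:first}
\|\partial_3f\|+\|x_3\nabla f\|+k\|x_3f\|\lesssim N .
\end{equation}
Since $(\Delta+k^2)(x_3f)=2\partial_3f+x_3g$, the case $Q=kx_3$ follows. By
elliptic regularity, $\|x_3f\|_{H^2}\lesssim kN$. Together with
\eqref{eq:h1}, this yields
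\[
\|x_3\nabla^2f\|+\|\nabla f\|\lesssim kN .
\]
Now $\|Tf\|\lesssim N$ by \eqref{eq:first}, and
$\|\nabla\partial_3f\|\lesssim\|\nabla Tf\|+kN$. Moreover,
\[
[\Delta,T]=-2Y\cdot\nabla\partial_3
-2x_3(\partial_jY_l)\partial_j\partial_l-\Delta(x_3Y)\cdot\nabla .
\]
Therefore $g_1:=(\Delta+k^2)Tf=Tg+[\Delta,T]f$ satisfies
$\|g_1\|\lesssim kN+\|\nabla Tf\|$. Since $Tf$ vanishes on $\partial\Omega$,
\[
\|\nabla Tf\|^2\le k^2\|Tf\|^2+\|g_1\|\|Tf\|\lesssim k^2N^2+N\|\nabla Tf\| .
\]
Thus $\|\nabla Tf\|+\|g_1\|\lesssim kN$, which is the case $Q=T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
Let $\mu(\omega)d\omega$ be the spectral measure of $u_0$ for $-\Delta_D$, and
write $\omega=k^2$. By (F1), Stone's formula and the Cauchy--Schwarz inequality
for the spectral projectors, we have
$u(t)=\int_0^\infty e^{-it\omega}v_\omega\,d\omega$ locally in space, with
\[
\|\chi v_\omega\|^2\le
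\pi^{-1}\|\chi(-\Delta_D-\omega-i0)^{-1}\chi\|\,\mu(\omega)
\]
for real $\chi\in C_c^\infty(\R^3)$. For almost every $\omega$, $v_\omega$
solves $(\Delta+k^2)v_\omega=0$ with the Dirichlet condition, and is smooth in
$\overline\Omega$. By (F1) and elliptic regularity, for $0\le s\le2$,
\[
\|v_\omega\|_{H^s(\A)}^2\lesssim\langle k\rangle^{2s-1}\mu(\omega),
\qquad\text{and}\quad
\|\zeta v_\omega\|_{H^2}^2\lesssim\mu(\omega)\ \text{ if }k\le k_0 .
\]
For $k\ge k_0$, Lemma \ref{lem:helm} applies to $v_\omega$ with
$N^2\lesssim k\mu(\omega)$. In particular
$\|\zeta v_\omega\|^2_{H^{s+1/8}}\lesssim k^{2s}\mu(\omega)$, and
\eqref{eq:smooth} follows from Plancherel's theorem in time.

In the frequency localized case, $k\sim h^{-1}$ and
$\int N^2d\omega\lesssim h^{-1}$. By Plancherel's theorem, \eqref{eq:h1} gives
$\N(w)^2\lesssim h\cdot h^{-3/4}\cdot h^{-1}$, and \eqref{eq:h2} gives
$\N(Tw)^2+h^{-2}\N(x_3w)^2\lesssim h\cdot h^{-2}\cdot h^{-1}$.
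\end{proof}

\section{Reduction to semiclassical times near the obstacle}

This section contains the proof of Theorem \ref{thm:lin}. Let
$\psi\in C_c^\infty((0,\infty))$, let $h$ be small, and let
$u(t)=e^{it\Delta_D}u(0)$, where $u(0)$ is in the range of
$\psi(-h^2\Delta_D)$ and $\|u(0)\|\le1$. Take
$\widetilde\psi\in C_c^\infty(\R)$ equal to one on the support of $\psi$, and
$K:=\widetilde\psi(-h^2\Delta_D)$. We write
\[
u=Kz+Kw,\qquad z:=(1-\zeta)u,\quad w:=\zeta u .
\]
By (F2) and Young's inequality,
\begin{equation}\label{eq:bern}
\|K\|_{L^q\to L^b}\lesssim h^{-3(1/q-1/b)},\qquad q\le b .
\end{equation}

\subsection{The first term: away from the obstacle}

For any linear solution $u$, frequency localized or not, $z=(1-\zeta)u$ solves
$(i\partial_t+\Delta)z=-[\Delta,\zeta]u$ in the whole space. By (F3) and
\eqref{eq:smooth}, if $a>2$, $\frac2a+\frac3q=\frac32$ and $s\in\{0,1\}$,
\begin{equation}\label{eq:ext}
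\|z\|_{L^aW^{s,q}}\lesssim\|u(0)\|_{H^s}.
\end{equation}
With \eqref{eq:bern}, we get for all the exponents of Theorem \ref{thm:lin}
\begin{equation}\label{eq:Kz}
\|Kz\|_{L^aL^b}\lesssim h^{-(\frac32-\frac2a-\frac3b)} .
\end{equation}

\subsection{The second term: near the obstacle}

Here the loss in the smoothing effect has to be compensated. We will show

\begin{prop}\label{prop:near}
We have $\|Kw\|_{L^4L^\infty}\lesssim h^{-1}$ and
$\|Kw\|_{L^2L^\infty}\lesssim h^{-15/16}$.
\end{prop}

The first ingredient is a horizontal Strichartz estimate, valid near any
smooth boundary.

\begin{lem}\label{lem:PV}
If $W\in C_c^1(\R;H^2\cap H^1_0(\Omega))$, then
\[
\int_\R\|W(t)\|_*^4\,dt\lesssim h^{-1}\N(W)^4 .
\]
\end{lem}

\begin{proof}
Let $G:=(i\partial_t+\Delta)W$. First,
\[
\sup_t\|W\|^2\le2\int\|W\|\|G\|\,dt\le\N(W)^2 .
\]
Next, we integrate in time the identity of Lemma \ref{lem:virial}, with $X$ a
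compactly supported extension of $n$. This gives
\[
\int\!\!\int_{\partial\Omega}|\partial_nW|^2
\lesssim\int\big(\|W\|^2+\|\nabla W\|^2+\|G\|^2\big)dt\le h^{-1}\N(W)^2 .
\]
We now integrate Lemma \ref{lem:inter}, with $\nu=2$ and the single function
$W$, and let $\eta\to0$. With $m=\int|W|^2dx_3$, we obtain from
\eqref{eq:errors}
\[
\int\|m\|^2_{\dot H^{1/2}(\R^2)}dt\lesssim\sup_t\|W\|^2
\Big(\int\!\!\int_{\partial\Omega}|\partial_nW|^2
+\int\|G\|\|\nabla W\|\,dt\Big)\lesssim h^{-1}\N(W)^4 .
\]
Finally, $\|W\|_*^2=\|m\|_{L^4(\R^2)}\lesssim\|m\|_{\dot H^{1/2}(\R^2)}$.
\end{proof}

The second ingredient says that a wave close to the trapped set cannot be
large.

\begin{lem}\label{lem:thin}
At every time,
\[
\|Kw\|_{L^\infty}^2\lesssim h^{-1/2}\|w\|_*
\big(\|Tw\|_*+h^{-1}\|x_3w\|_*+\|w\|_*\big).
\]
\end{lem}

\begin{proof}
By (F2) and the Cauchy--Schwarz inequality,
\[
|Kw(x)|^2\lesssim(\phi_h*|w|^2)(x)
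\le\int_\R\big|\phi_h*\partial_3|w|^2\big|(x',y_3)\,dy_3 .
\]
As $|w|^2\in W^{1,1}(\R^3)$, we have in the whole space
\[
\partial_3|w|^2=2\re(\bar w\,Tw)+\dv(x_3Y|w|^2)-|w|^2\dv(x_3Y).
\]
In the second term we let the derivative fall on $\phi_h$, and use
$|\nabla\phi_h|\lesssim h^{-1}\phi_h$. Thus
\[
\big|\phi_h*\partial_3|w|^2\big|
\lesssim\phi_h*\Big(|w|\big(|Tw|+h^{-1}|x_3w|+|w|\big)\Big).
\]
After integration in the vertical variable, the right-hand side is a
convolution on $\R^2$ with $\int\phi_h\,dx_3$. This kernel has norm
$O(h^{-1/2})$ in $L^{4/3}(\R^2)$, and H\"older's inequality ends the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:near}]
Let $\varphi\in C_c^\infty((-1,2))$ be equal to one on $[0,1]$. For
$l\in\mathbb Z$, set $\varphi_l(t):=\varphi(t/h-l)$, $I_l:=[lh,(l+1)h]$, and
\[
A_l:=\N(\varphi_lw),\qquad
B_l:=\N(\varphi_lTw)+h^{-1}\N(\varphi_lx_3w)+A_l .
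\]
The functions $w$, $Tw$ and $x_3w$ are smooth and vanish on $\partial\Omega$,
so Lemma \ref{lem:PV} applies to their products with $\varphi_l$. With Lemma
\ref{lem:thin}, we get
\begin{equation}\label{eq:window}
\int_{I_l}\|Kw\|_{L^\infty}^4dt\lesssim h^{-2}A_l^2B_l^2 .
\end{equation}
Since $|\varphi_l'|\lesssim h^{-1}$, we have
$\sum_l\N(\varphi_lW)^2\lesssim\N(W)^2$ for any $W$. Hence, by \eqref{eq:N},
\[
\sum_lA_l^2\lesssim h^{-3/4},\qquad\sum_lB_l^2\lesssim h^{-2}.
\]
In addition $A_l\lesssim1$, because $\|u(t)\|+h\|\nabla u(t)\|\lesssim1$ for
all $t$.

The sum of the $A_l^2$ carries the loss. It is not needed for the first
estimate:
\[
\int_\R\|Kw\|_{L^\infty}^4dt\lesssim h^{-2}\,\sup_lA_l^2\,\sum_lB_l^2
\lesssim h^{-4}.
\]
For the second one, we use \eqref{eq:window} and the Cauchy--Schwarz
inequality, first on each $I_l$ and then in $l$:
\[
\int_\R\|Kw\|_{L^\infty}^2dt\lesssim h^{-1/2}\sum_lA_lB_l
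\lesssim h^{-\frac12-\frac38-1}=h^{-15/8}.\qedhere
\]
\end{proof}

\subsection{Conclusion}

Proposition \ref{prop:near}, conservation of mass, \eqref{eq:smooth} and
\eqref{eq:bern} give $\|Kw\|_{L^aL^b}\lesssim h^{-\alpha}$ in the following
five cases:
\[
\begin{array}{c|ccccc}
(a,b)&(\infty,6)&(4,\infty)&(2,\infty)&(2,2)&(\infty,2)\\ \hline
\alpha&1&1&15/16&0&0
\end{array}
\]
The points $(1/a,1/b)$ of the table are the vertices of the pentagon
\[
0\le\tfrac1a\le\tfrac12,\qquad0\le\tfrac1b\le\tfrac12,\qquad
\tfrac2a+\tfrac3b\ge\tfrac12 ,
\]
and the first two span the edge $\frac2a+\frac3b=\frac12$. By H\"older's
inequality, we can take $\alpha=1$ on this edge, and some $\alpha<1$ at every
other point of the pentagon. By \eqref{eq:Kz}, the same holds for $Kz$, for the
exponents of Theorem \ref{thm:lin}.

It remains to consider data with spectrum in a fixed bounded interval. For
these we take $K=\widetilde\psi(-\Delta_D)$, with $\widetilde\psi=1$ on that
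interval. Then $w\in L^2L^2\cap L^\infty L^2$ by \eqref{eq:smooth}, so
\eqref{eq:bern} and \eqref{eq:ext} give $\|u\|_{L^aL^b}\lesssim\|u(0)\|$.

This proves (1). As $\|\psi(-h^2\Delta_D)u_0\|\lesssim h\|u_0\|_{H^1}$, we get
(2) by summing a geometric series over dyadic values of $h$. \qed

\section{A Morawetz estimate by reflection}

We turn to the nonlinear equation. The following a priori bound uses only the
sign of $x_3n_3$.

\begin{prop}\label{prop:mor}
Assume that $x_3n_3\ge0$ on $\partial\Omega$. Let $I$ be a compact interval,
and let $u\in C(I;H^1_0)\cap L^{p-1}(I;L^\infty)$ solve \eqref{eq:nls}. Then,
with a universal constant,
\[
\|u\|_{L^{12}(I;L^4)}^{12}\le C\sup_I\|u\|^5\,\sup_I\|\nabla u\|^7 .
\]
\end{prop}

\begin{proof}
Note that $G:=|u|^{p-1}u\in L^1(I;H^1_0)$. Let $\psi_0\in C_c^\infty(\R)$ be
equal to one near zero, let $\delta>0$, and $\sigma(x',x_3):=(x',-x_3)$. We
apply Lemma \ref{lem:inter} with $\nu=1$ to the pair
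\[
W_1:=\psi_0(-\delta^2\Delta_D)u\ \text{ on }\Omega,\qquad
W_2:=W_1\circ\sigma\ \text{ on }\sigma(\Omega).
\]
The total marginal $m(t,x_3)=\int(|W_1|^2+|W_2|^2)\,dx'$ is even and
nonnegative. The function $\gamma_\eta'$ is odd and nondecreasing, hence so is
$X_3=\gamma_\eta'*m$. Therefore $X\cdot n=X_3(x_3)n_3\ge0$ on the boundaries of
both domains, that is, $\mathcal B\ge0$. We are left with
\[
\int_ID_\eta(m)\,dt+\int_I\mathcal S\,dt\le2\sup_I|M|
\lesssim\sup_I\|u\|^3\,\sup_I\|\nabla u\| .
\]

Let $\delta\to0$, with $\eta$ fixed. Then $W_1\to u$ in $C(I;H^1_0)$ and
$(i\partial_t+\Delta)W_1\to G$ in $L^1(I;L^2)$, so both integrals pass to the
limit. In the limit, $\mathfrak s=0$ because $\bar uG$ is real. The two
functions contribute equally to $\mathcal S$, and
\[
\mathcal S=2\re\int\bar G\,(4X\cdot\nabla u+2u\dv X)
=\frac{4(p-1)}{p+1}\int|u|^{p+1}\dv X\ge0 .
\]
Letting $\eta\to0$, we find that the even marginal $m$ built from $u$ satisfies
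\[
\int_I\|\partial_3m\|_{L^2(\R)}^2\,dt
\lesssim\sup_I\|u\|^3\,\sup_I\|\nabla u\| .
\]
To conclude, we use the Gagliardo--Nirenberg inequalities on the line and on
each horizontal plane:
\[
\|m\|_{L^\infty}^3\lesssim\|m\|_{L^1}\|\partial_3m\|_{L^2}^2,\qquad
\|u\|_{L^4}^4\lesssim\|m\|_{L^\infty}\|\nabla u\|^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We fix $r$ with $\max(2,p-1)<r<4$, and write $G:=|u|^{p-1}u$.

\subsection{Global existence}

By Theorem \ref{thm:lin}, the linear flow maps $H^1_0$ to $L^rL^\infty$. On an
interval $I$,
\[
\|G\|_{L^1H^1}\lesssim|I|^{1-\frac{p-1}r}\|u\|_{L^rL^\infty}^{p-1}
\|u\|_{L^\infty H^1},
\]
and
\[
\big\||u|^{p-1}u-|v|^{p-1}v\big\|_{L^1L^2}\lesssim
\big(\|u\|_{L^{p-1}L^\infty}+\|v\|_{L^{p-1}L^\infty}\big)^{p-1}
\|u-v\|_{L^\infty L^2}.
\]
As in \cite{BGTe,PV09}, the Duhamel map is then a contraction, for the
$L^\infty L^2$ distance, on a ball of $L^\infty H^1_0\cap L^rL^\infty$, when
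$|I|$ is small in terms of $\|u_0\|_{H^1}$. The second inequality also gives
the stated uniqueness. Since $G\in L^1(I;H^1_0)$, the solution is continuous in
$H^1_0$, and the usual spectral regularization shows that the mass $\|u\|^2$
and the energy $\frac12\|\nabla u\|^2+\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}$ are
conserved.

The solution is thus global. By Proposition \ref{prop:mor},
\begin{equation}\label{eq:apriori}
\|u\|_{L^\infty(\R;H^1)}+\|u\|_{L^{12}(\R;L^4)}\le\Lambda,
\end{equation}
where $\Lambda$ depends only on $\|u_0\|_{H^1}$.

\subsection{The function spaces}

Define $\rho\in(2,\infty)$ and $q_1,q_2\in(2,6)$ by
\[
1-\frac2\rho=\frac{p-1}r,\qquad\frac1{q_1}=\frac12-\frac2{3\rho},\qquad
\frac1{q_2}=\frac12-\frac1{12\rho}.
\]
With norms in time taken over $I$, we set
\[
\|u\|_{Z(I)}:=\big\||u|+|\nabla u|\big\|_{L^\rho(L^{q_1}+L^{q_2})},\qquad
\|G\|_{Z'(I)}:=\big\||G|+|\nabla G|\big\|_{L^{\rho'}(L^{q_1'}\cap L^{q_2'})}.
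\]
Let $v=e^{it\Delta_D}v_0$, with $v_0\in H^1_0$. By \eqref{eq:ext},
$(1-\zeta)v\in L^\rho W^{1,q_1}$. By \eqref{eq:smooth} and the embedding
$H^{1/8}\subset L^{24/11}$, we have
$\zeta v\in L^2W^{1,24/11}\cap L^\infty H^1\subset L^\rho W^{1,q_2}$. Hence
\begin{equation}\label{eq:Z}
\|v\|_{Z(\R)}\lesssim\|v_0\|_{H^1}.
\end{equation}
The linear flow is unitary on $H^1_0$. By duality, for $G\in L^1(I;H^1_0)$,
\begin{equation}\label{eq:dual}
\Big\|\int_Ie^{-is\Delta_D}G(s)\,ds\Big\|_{H^1}\lesssim\|G\|_{Z'(I)} .
\end{equation}

Now define $b_1,b_2$ by $\frac{p-1}{b_j}=1-\frac2{q_j}$. H\"older's inequality
gives
\begin{equation}\label{eq:holder}
\big\||u|^{p-1}u\big\|_{Z'(I)}\lesssim
\big(\|u\|_{L^rL^{b_1}}+\|u\|_{L^rL^{b_2}}\big)^{p-1}\|u\|_{Z(I)} .
\end{equation}
We have $\frac2r+\frac3{b_1}=\frac2{p-1}<\frac32$, $b_1<b_2<\infty$, and
$\frac2r>\frac12$. Both points $(1/r,1/b_j)$ therefore lie in the open set
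\[
\mathcal P:=\Big\{(x,y):\ 0<x<\tfrac12,\ y>0,\
\tfrac12<2x+3y<\tfrac32\Big\}.
\]
For $\theta>0$ small enough, we can then write
\[
\Big(\frac1r,\frac1{b_j}\Big)=\theta\Big(\frac1{12},\frac14\Big)
+(1-\theta)\Big(\frac1{a_j},\frac1{c_j}\Big),\qquad
\Big(\frac1{a_j},\frac1{c_j}\Big)\in\mathcal P .
\]
We set
$\|u\|_{S(I)}:=\|u\|_{Z(I)}+\sum_{j=1,2}\|u\|_{L^{a_j}(I;L^{c_j})}$. By
\eqref{eq:holder} and H\"older's inequality,
\begin{equation}\label{eq:nonlin}
\big\||u|^{p-1}u\big\|_{Z'(I)}\lesssim
\|u\|_{L^{12}(I;L^4)}^{\theta(p-1)}\,\|u\|_{S(I)}^{1+(1-\theta)(p-1)} .
\end{equation}

\subsection{End of the proof}

By Theorem \ref{thm:lin} and \eqref{eq:Z}, the linear flow maps $H^1_0$ to
$S(\R)$. Since $G\in L^1_{\rm loc}(\R;H^1_0)$, the solution $u$ belongs to
$S(I)$ for every compact $I$. All the time exponents in $S$ are larger than
$2>\rho'$, so the Christ--Kiselev lemma \cite{CK01} and \eqref{eq:dual} bound
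the Duhamel term in $S(I)$ by $\|G\|_{Z'(I)}$. With \eqref{eq:nonlin}, we
obtain for every compact interval $I$
\[
\|u\|_{S(I)}\le C\Lambda+C\|u\|_{L^{12}(I;L^4)}^{\theta(p-1)}
\|u\|_{S(I)}^{1+(1-\theta)(p-1)} .
\]
The time exponents are also finite, so $\|u\|_{S(I)}$ depends continuously on
the endpoints of $I$. It follows that $\|u\|_{S(I)}\le2C\Lambda$ whenever
$\|u\|_{L^{12}(I;L^4)}$ is small in terms of $\Lambda$. By \eqref{eq:apriori},
$\R$ is covered by finitely many intervals with this property. Hence
$\|u\|_{S(\R)}$ and $\|G\|_{Z'(\R)}$ are finite. By \eqref{eq:dual},
$e^{-it\Delta_D}u(t)$ has limits $v_\pm$ in $H^1_0$ as $t\to\pm\infty$.

It remains to compare $v=e^{it\Delta_D}v_\pm$ with a free wave. The map
$t\mapsto\zeta v(t)\in H^1$ is uniformly continuous, and square integrable by
\eqref{eq:smooth}, so it tends to zero at infinity. By (F3) and
\eqref{eq:smooth}, $e^{-it\Delta}(1-\zeta)v(t)$ converges in $H^1(\R^3)$. Its
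limit as $t\to\pm\infty$ is the required $u_\pm$. \qed

\appendix
\section{Virial identities}\label{app}

In this appendix, $\Omega$ is the exterior of any smooth compact obstacle, and
$I$ is a compact interval. For $W\in W^{1,1}(I;H^2\cap H^1_0(\Omega))$, we
write $G:=(i\partial_t+\Delta)W$ and $J:=2\im(\bar W\nabla W)$. After extension
by zero,
\begin{equation}\label{eq:mass}
\partial_t|W|^2+\dv J=2\im(\bar WG)\quad\text{in }I\times\R^3 .
\end{equation}
The two lemmas below are classical, see \cite{PV09}. We include the proofs
because we need source terms, and several functions at once.

\begin{lem}\label{lem:virial}
Let $X$ be a smooth real vector field, independent of time, and bounded with
its derivatives on the support of $W$. For almost every $t$,
\begin{multline*}
\frac d{dt}\int X\cdot J=\int\Big(4\partial_jX_l\re(\partial_jW\partial_l\bar W)
+\nabla\dv X\cdot\nabla|W|^2\Big)\\
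+2\int_{\partial\Omega}X\cdot n\,|\partial_nW|^2
+\re\int\bar G\,(4X\cdot\nabla W+2W\dv X).
\end{multline*}
\end{lem}

\begin{proof}
The operator $\mathcal X:=2X\cdot\nabla+\dv X$ is antisymmetric on $H^1_0$, and
$\int X\cdot J=\im\int\bar W\mathcal XW$. The left-hand side thus equals
$2\re\int(\bar G-\Delta\bar W)\mathcal XW$. On the boundary
$\nabla W=(\partial_nW)n$, so Green's formula gives
\begin{multline*}
-2\re\int\Delta\bar W\,\mathcal XW
=4\int_{\partial\Omega}X\cdot n\,|\partial_nW|^2
+2\int\dv(X|\nabla W|^2)\\
+\int\Big(4\partial_jX_l\re(\partial_jW\partial_l\bar W)
+\nabla\dv X\cdot\nabla|W|^2\Big).
\end{multline*}
The second term on the right is
$-2\int_{\partial\Omega}X\cdot n\,|\partial_nW|^2$.
\end{proof}

Let now $y=x'$ if $\nu=2$, and $y=x_3$ if $\nu=1$. Consider finitely many
functions $W_\alpha$ as above, each on its own domain $\Omega_\alpha$. We
denote by $m$, $\mathbf j$, $\mathbf e$ and $\mathfrak s$ the functions of
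$(t,y)$ obtained by summing over $\alpha$, and integrating in the remaining
space variables, the densities
\[
|W_\alpha|^2,\quad 2\im(\bar W_\alpha\nabla_yW_\alpha),\quad
\re(\nabla_yW_\alpha\otimes\nabla_y\bar W_\alpha),\quad
2\im(\bar W_\alpha G_\alpha).
\]
Let $\gamma_\eta:=e^{\eta\Delta_y}|y|$. This function is smooth, even and
convex, and $|\nabla\gamma_\eta|\le1$. We set $X:=\nabla\gamma_\eta*m$, viewed
as a vector field on $\R^3$ along the $y$ directions, and
$M(t):=\int_{\R^\nu}X\cdot\mathbf j\,dy$.

\begin{lem}\label{lem:inter}
For almost every $t$, we have $M'\ge D_\eta(m)+\mathcal B+\mathcal S$, where
$c_\nu>0$ and
\begin{align*}
D_\eta(m)&:=c_\nu\int|\xi|^{3-\nu}e^{-\eta|\xi|^2}|\widehat m(\xi)|^2d\xi,
\qquad
\mathcal B:=2\sum_\alpha\int_{\partial\Omega_\alpha}
X\cdot n\,|\partial_nW_\alpha|^2,\\
\mathcal S&:=\int(\nabla\gamma_\eta*\mathfrak s)\cdot\mathbf j
+\sum_\alpha\re\int\bar G_\alpha
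(4X\cdot\nabla W_\alpha+2W_\alpha\dv X).
\end{align*}
Moreover, taking $L^2$ norms of the whole family, and uniformly in $\eta$,
\begin{equation}\label{eq:errors}
|M|\lesssim\|W\|^3\|\nabla W\|,\qquad|X|\le\|W\|^2,\qquad
|\mathcal S|\lesssim\|W\|^2\|G\|\|\nabla W\| .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:mass},
$\partial_tX=-\nabla^2\gamma_\eta*\mathbf j+\nabla\gamma_\eta*\mathfrak s$.
Lemma \ref{lem:virial} then gives
\begin{multline*}
M'=\iint\nabla^2\gamma_\eta(y-\tilde y):
\big(4\mathbf e(y)m(\tilde y)-\mathbf j(y)\otimes\mathbf j(\tilde y)\big)
\,dy\,d\tilde y\\
+\int(\Delta\gamma_\eta*\nabla m)\cdot\nabla m+\mathcal B+\mathcal S .
\end{multline*}
The second integral is $D_\eta(m)$, since the Fourier transform of
$\Delta|y|$ is a positive multiple of $|\xi|^{1-\nu}$. For $\xi\in\R^\nu$, the
Cauchy--Schwarz inequality gives
$(\xi\cdot\mathbf j)^2\le4m\,\mathbf e(\xi,\xi)$, whence
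\[
(\xi\cdot\mathbf j(y))(\xi\cdot\mathbf j(\tilde y))
\le2m(\tilde y)\,\mathbf e(y)(\xi,\xi)+2m(y)\,\mathbf e(\tilde y)(\xi,\xi).
\]
As $\nabla^2\gamma_\eta$ is even and positive semidefinite, the first integral
is nonnegative after symmetrization in $(y,\tilde y)$. Finally,
\eqref{eq:errors} follows from $|\nabla\gamma_\eta|\le1$ and from
\[
|\dv X|\le\|\nabla m\|_{L^1}\le2\|W\|\|\nabla W\|,\quad
\|\mathbf j\|_{L^1}\le2\|W\|\|\nabla W\|,\quad
\|\mathfrak s\|_{L^1}\le2\|W\|\|G\| .\qedhere
\]
\end{proof}

\end{document}
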